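\documentclass[10pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage[square,comma,numbers,sort&compress]{natbib}
\usepackage[small]{titlesec}
\usepackage{parskip}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\cw}{\operatorname{cw}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\runs}{\operatorname{runs}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}

\title{\textsc{Clique-Width at Most Six Can Be Decided in Polynomial Time}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

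\begin{abstract}
We prove that for each $k \le 6$, the graphs of clique-width at most $k$ can be recognized in polynomial time, and that a $k$-expression can be found whenever one exists. This extends the algorithm of Corneil, Habib, Lanlignel, Reed, and Rotics for $k = 3$. The only obstacle to dynamic programming is a large family of vertex sets that all attach to the rest of the graph in the same way. We show that with at most six labels, some member of any such family can be built in a bounded number of stretches. This allows the members to be sorted, which leaves polynomially many subproblems.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Clique-width grew out of the work of Courcelle, Engelfriet, and Rozenberg~\cite{cer} on graph grammars. It is a standard extension of tree-width to dense graphs, and it owes much of its prominence to Courcelle, Makowsky, and Rotics~\cite{cmr}. They showed that every property expressible in monadic second-order logic with quantification over vertex sets can be tested in linear time on graphs of bounded clique-width, once a suitable expression for the graph is given. We refer to Dabrowski, Johnson, and Paulusma~\cite{djp} for a survey.

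We consider only finite, simple graphs. A \emph{$k$-expression} builds a graph with vertex labels in $[k] = \{1,\dots,k\}$ by four operations: creating a labeled vertex, taking the disjoint union of two labeled graphs, adding all edges between two different labels, and changing every occurrence of one label to another. The \emph{clique-width} $\cw(G)$ is the least $k$ for which some $k$-expression builds~$G$.

The graphs of clique-width at most two are the cographs~\cite{co}. In 2000, Corneil, Habib, Lanlignel, Reed, and Rotics~\cite{chlrr} gave a polynomial-time algorithm for clique-width at most three. Fellows, Rosamond, Rotics, and Szeider~\cite{frrs} proved that deciding whether $\cw(G) \le k$ is NP-complete when $k$ is part of the input, and asked what happens when $k$ is fixed. The survey~\cite[Section~1.3]{djp} lists this question as open for every $k \ge 4$. Very recently, Balab\'an~\cite{balaban} proved that the problem is NP-complete for $k = 92$. There are also fixed-parameter approximation algorithms, beginning with that of Oum and Seymour~\cite{os} and now reaching a factor of two~\cite{twoapprox}, but these do not determine the clique-width. We answer the question for $k = 4$, $5$, and~$6$.

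\begin{theorem}
\label{thm:main}
For each $k \le 6$, there is a polynomial-time algorithm that, given a graph~$G$, either constructs a $k$-expression for~$G$ or correctly reports that $\cw(G) > k$.
\end{theorem}

The degree of the polynomial depends on Ramsey numbers, and we do not try to make it small.

Two vertices of a set~$X$ lie in the same \emph{class} of~$X$ if they have the same neighbors outside~$X$. The vertex set of a subexpression of a $k$-expression has at most $k$ classes. If there were only polynomially many such sets, dynamic programming would solve the problem. There can be exponentially many, because of the following structure. We write $\adj(u,v) = 1$ if $u$ and $v$ are adjacent and $\adj(u,v) = 0$ otherwise.

A \emph{flower} in a graph consists of disjoint nonempty vertex sets, called \emph{petals}, a coloring of their vertices in which every color occurs in every petal, and a symmetric $0/1$ matrix~$H$ indexed by the colors. Writing $H(u,v)$ for the entry at the colors of $u$ and~$v$, we require that
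\begin{itemize}
\item $\adj(u,v) = H(u,v)$ whenever $u$ and $v$ lie in different petals;
\item vertices of the same color have the same neighbors outside the petals; and
\item each petal is connected by its \emph{irregular pairs}, which are the pairs of distinct vertices $u,v$ of the petal with $\adj(u,v) \ne H(u,v)$.
\end{itemize}
For example, a set of pairwise twins is a flower with one color and one-vertex petals. Any union of petals has at most as many classes as there are colors.

To reduce the number of unions that must be examined, we would like to exchange one petal of an expression for another. This is hard to do when the construction of the petal is finely interleaved with that of the rest of the graph, and indeed Balab\'an's reduction works by forcing two constructions to interleave. A \emph{factor} of an expression is the vertex set of a subexpression, possibly with the vertex set of one smaller subexpression removed. Our structural result is that six labels cannot force every petal to be interleaved.

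\begin{theorem}
\label{thm:flower}
For every $q$ there are $N$ and $c$ with the following property. If $\cw(G) \le k \le 6$ and $G$ has a flower with $N$ petals and at most $q$ colors, then $G$ has a $k$-expression in which one of these petals is a union of at most $c$ factors.
\end{theorem}

Bounding the interleaving in an optimal decomposition is an established method. It underlies the typical sequences of Bodlaender and Kloks~\cite{bk}, and Boja\'nczyk and Pilipczuk~\cite{bp} formulated it, in terms of factors, as their dealternation lemma for tree-width. Analogues for rank-width appear in~\cite{jko,ks}. We use the same idea of pausing one part of a construction at its cheapest moment. For clique-width such a pause is not always possible, and much of our work lies in describing when it fails.

Section~\ref{sec:derivations} replaces expressions by nested partitions, and Section~\ref{sec:paths} studies their long paths. Theorem~\ref{thm:flower} is proved in Section~\ref{sec:flowers}, which is the only place where we count on having at most six labels. Section~\ref{sec:bundles} describes how the flowers of a graph fit together, and Section~\ref{sec:sorting} shows how to sort their petals. In Section~\ref{sec:algorithm}, we deduce Theorem~\ref{thm:main}.

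\section{Derivations}
\label{sec:derivations}

From now on, $k \le 6$ is fixed. A set $A$ is \emph{complete} to a set $B$ if every vertex of $A$ is adjacent to every vertex of~$B$. In particular, no nonempty set is complete to itself.

Let $\Gamma$ be a graph and let $O$, the \emph{hole}, be a possibly empty set of at most $k$ of its vertices. A \emph{derivation} of $\Gamma$ is a rooted tree in which every internal node has two children. It has one leaf for $O$, if $O$ is nonempty, and one leaf for each other vertex. We write $X_t$ for the set of vertices at the leaves under the node~$t$. Each node $t$ carries a partition $\cP_t$ of $X_t$ into at most $k$ parts, which are singletons if $t$ is a leaf. An edge \emph{crosses at~$t$} if its ends lie under different children of~$t$. There are two conditions.
\begin{itemize}
\item[(D1)] If $s$ is a child of $t$, then every part of $\cP_s$ is contained in a part of $\cP_t$.
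\item[(D2)] If $uv$ crosses at $t$, then the part of $\cP_t$ containing $u$ is complete to the part containing~$v$.
\end{itemize}
Whenever we describe a partition, empty parts are to be discarded. Derivations with an empty hole are the binary partition trees of Courcelle, Heggernes, Meister, Papadopoulos, and Rotics~\cite{chmpr}, and the next fact is theirs.

\begin{observation}
\label{obs:expression}
A graph has a $k$-expression precisely when it has a derivation with an empty hole. A derivation can be converted in polynomial time to an expression with the same tree of unions.
\end{observation}

Indeed, the label classes immediately after the unions of an expression satisfy (D1) and~(D2). Conversely, at each node $t$ of a derivation we can rename and merge the labels of the children to agree with $\cP_t$, take the union, and join every two parts that are complete to each other.

\begin{observation}
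\label{obs:uniform}
If $s$ is a child of $t$, then two vertices of $X_s$ in the same part of $\cP_t$ have the same neighbors outside $X_s$. In particular, each part of $\cP_s$ lies in one class of~$X_s$.
\end{observation}

This holds because an edge leaving $X_s$ crosses at $t$ or above it.

The algorithm builds derivations from fragments, and a fragment must deliver its labels in a usable state. A \emph{task} is a pair $(O,\Lambda)$ of graphs whose vertex sets are subsets of $[k]$, together with a \emph{shade} in $[k]$ for each vertex of each graph. An \emph{instance} of the task is a graph $\Gamma$ with shaded vertices that contains $O$ as an induced subgraph, with the same shades. A \emph{solution} is a derivation of $\Gamma$ with hole $O$, together with a shade-preserving map $\lambda\colon V(\Gamma) \to V(\Lambda)$ that is constant on each part at the root, such that $\lambda^{-1}(i)$ is complete to $\lambda^{-1}(j)$ for every edge $ij$ of~$\Lambda$. Thus all vertices in a part of any $\cP_t$ have the same shade. The \emph{trivial task} has $O$ empty and $\Lambda$ a single vertex. For a graph of that one shade, it asks only for a derivation.

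We use two operations on derivations. To \emph{restrict} a derivation to a nonempty set that contains or avoids $O$, we intersect all parts with this set, delete empty nodes, and suppress nodes left with one child. For the second operation, suppose that we replace each vertex of some leaf by a set of new vertices having its neighbors outside that leaf, so that adjacent vertices of the leaf become sets complete to each other. Some of these sets, but not all, may be empty. Given a derivation of their union in which each part at the root lies within one of the sets, we may \emph{graft} it in place of the leaf. Above the leaf, each new vertex goes in the part of the vertex it replaces. Both operations preserve (D1) and~(D2). Together they give the usual treatment of modules~\cite{co}.

\begin{observation}
\label{obs:module}
In a solution, let $Y$ be a set that avoids $O$ and has one class and one shade, and let $v \in Y$. Deleting $Y \setminus \{v\}$ and grafting the restriction to $Y$ in place of $v$ gives another solution.
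\end{observation}

A \emph{skeleton} of a derivation is a set of nodes containing the root and the leaf $O$, if present, in which every member $x$ is of one of three forms:
\begin{itemize}
\item[(i)] no member lies strictly below $x$;
\item[(ii)] there is exactly one maximal member $y$ strictly below $x$; or
\item[(iii)] both children of $x$ are members.
\end{itemize}
Its \emph{pieces} are the sets $X_x \ne O$ from~(i) and the sets $X_x \setminus X_y$ from~(ii). They partition $V(\Gamma) \setminus O$. Any $h$ nodes lie in a skeleton with at most $6(h+2)$ members. To find it, we add the root and the leaf $O$, close under lowest common ancestors, and then add both children of every node that has members under both children.

\section{Long paths}
\label{sec:paths}

Throughout this section we fix a solution and a partition of $V(\Gamma)$ into two \emph{sides} $U$ and $W$, one of which contains~$O$. Every definition and statement also applies with the sides exchanged. A set is \emph{mixed} if it meets both sides. The \emph{profile} of a vertex consists of its side and its set of neighbors on the other side. We assume that there are at most $p$ profiles.

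We also fix a path $t_0,t_1,\dots,t_n$ in which $t_{i-1}$ is a child of $t_i$, and we call its indices \emph{times}. We write $X_i$ and $\cP_i$ for $X_{t_i}$ and $\cP_{t_i}$. The set added at time $i$ is $S_i = X_i \setminus X_{i-1}$. We let $\cQ_i$ be the restriction of $\cP_{i+1}$ to $X_i$, so that $\cP_i$ refines $\cQ_i$. Some times are designated as \emph{checkpoints}, and we assume that the number of checkpoints is sufficiently large in terms of~$p$.

For checkpoints $a < b$, we record the set of profiles that occur in $X_b \setminus X_a$. For the restriction of $\cP_b$ to $X_a$, we also record the number of parts, the number of parts meeting each side, and the number of pairs of parts that are complete to each other. By Ramsey's theorem, there are checkpoints $a_0 < \dots < a_h$ all of whose pairs have the same record, where $h$ is a constant to be chosen below.

We call $X_{a_0}$ the \emph{base} and $z = t_{a_{h-1}}$ the \emph{top}, and we set $e = a_{h-2}$. The \emph{fates} are the parts of the restriction of $\cP_z$ to~$X_e$. The \emph{core} of a fate is its intersection with the base.

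\begin{proposition}
\label{pro:fates}
The fates have the following properties.
\begin{itemize}
\item[\textup{(a)}] A vertex outside the base is adjacent to all or none of the vertices of a given fate that lie on the side opposite to it.
\item[\textup{(b)}] If a fate meets a side, then so does its core.
\item[\textup{(c)}] If two cores are complete to each other, then so are their fates.
\item[\textup{(d)}] For $1 \le s \le h-1$, the vertices of $X_{a_{s-1}}$ in a given fate lie in one part of $\cP_{a_s}$.
\end{itemize}
\end{proposition}

\begin{proof}
For a vertex outside $X_z$, part~(a) follows from Observation~\ref{obs:uniform}. Every other vertex outside the base has the same profile as a vertex of $X_{a_h} \setminus X_z$, so (a) holds for it as well. Parts~(b) and~(c) follow by comparing the records of $(a_0,a_{h-1})$ and $(a_{h-2},a_{h-1})$. For~(d), the restriction of $\cP_{a_s}$ to $X_{a_{s-1}}$ refines that of $\cP_z$ and has the same number of parts.
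\end{proof}

For $a_1 \le i \le e$, each part of $\cP_i$ lies in one fate, and each core lies in one part. We call this part the \emph{pillar} of the fate. The other parts avoid the base and are called \emph{transient}. We use the same terms for $\cQ_i$ when $a_1 \le i < e$. (Pillars and transient parts play the roles of the base and extra colors in~\cite{balaban}.) Let $n_W(i)$ be the number of transient parts of $\cQ_i$ contained in~$W$. Then $\cP_i$ has at least $n_W(i)$ such parts.

To pause the construction of $W$, we must take its vertices out of the transient parts it shares with~$U$. For $a_1 \le a < a_{h-3}$, call a vertex of $W$ \emph{movable at $a$} if it lies in a mixed transient part of $\cQ_a$. For $a < i \le e$, let $\cP_i^{a,W}$ be obtained from $\cP_i$ by transferring each of these vertices to the pillar of its fate. These partitions are nested, and $\cP_e^{a,W} = \cP_e$ by Proposition~\ref{pro:fates}(d). We say that $a$ is \emph{$W$-safe} if each $\cP_i^{a,W}$ satisfies (D2) at~$t_i$.

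There is only one way for safety to fail. A \emph{$W$-hook} consists of distinct fates $D$ and $B$ and vertices
\[
	u \in D \cap U, \qquad w,y \in D \cap W, \qquad v \in B \cap W,
\]
all outside the base, such that $\adj(u,v) = 1$, $\adj(u,w) = \adj(v,w) = 0$, and $D$ is complete to every fate whose core contains a neighbor of~$y$.

\begin{proposition}
\label{pro:hook}
Let $a_1 \le a < a_{h-3}$. A vertex in a mixed transient part of $\cQ_a$ has the same neighbors outside $X_a$ as each vertex in the core of its fate. Moreover, if $a$ is not $W$-safe, then $n_W(a) \ge 1$ and there is a $W$-hook.
\end{proposition}

\begin{proof}
Parts~(a)--(c) below are those of Proposition~\ref{pro:fates}. A vertex $g \notin X_a$ is adjacent to all or none of the mixed transient part, and to all or none of the corresponding core. By~(b), both sets meet the side opposite to~$g$. The first claim now follows from~(a).

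Suppose that $\cP_i^{a,W}$ violates (D2) for an edge $xy$ with $x \in X_{i-1}$ and $y \in S_i$. By the first claim, a movable $x$ can be replaced by a vertex in the core of its fate, so we may assume that $x$ is not movable. The parts of $\cP_i$ containing $x$ and $y$ are complete to each other. They are not both transient, because transient parts only shrink, and by~(c) they are not both pillars. Thus one is the pillar of a fate $D$ and the other is a transient part $R$. The violation consists of a movable vertex $w \in D$ that is nonadjacent to a vertex $v \in R$ that is not movable. Let $B$ be the fate of~$v$.

The vertex $v$ is adjacent to the whole core of $D$ but not to~$w$. Hence $v \in X_a$ by the first claim, and $v \in W$ by (a) and~(b). Its part in $\cQ_a$ is transient and is not mixed, so $n_W(a) \ge 1$.

If $y \in R$, then $y$ is adjacent to the core of $D$ and therefore to~$w$. The edge $wy$ crosses at $t_i$, so (D2) makes $w$ adjacent to $v$, a contradiction. Thus $y$ lies in the pillar of $D$, and is adjacent to~$v$. An edge from $y$ to a core crosses at $t_i$, so (D2) and~(c) show that $D$ is complete to the fate of that core. In particular, $y$ has no neighbor in the core of $D$ or of~$B$. Since $y$ is adjacent to $v \in B \cap W$, parts (a) and~(b) give $y \in W$.

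Finally, choose $u \in U$ in the part of $\cQ_a$ containing~$w$. The core of $D$ contains a vertex of $U$, which is adjacent to $v$ and not to~$y$. By~(a), the same is true of~$u$. Applying (a) to $u$ shows that it has no neighbor in $D \cap W$. Therefore $u$ is nonadjacent to $w$, and $B \ne D$.
\end{proof}

The \emph{state} of a time $i$ consists of $n_U(i)$, $n_W(i)$, and whether $i$ is safe for each side. There are boundedly many states. By Ramsey's theorem, we can choose $h$ so that there are $b_0 < b_1 < b_2 < b_3$ among $a_1,\dots,a_{h-3}$ for which the same set of states occurs in each of $[b_0,b_1)$, $[b_1,b_2)$, and $[b_2,b_3)$. We call all of this data a \emph{window}. The window is \emph{blocked on $W$} if
\begin{itemize}
\item[(B1)] there is a $W$-hook;
\item[(B2)] for $b_0 \le i \le b_1$, some transient part of $\cP_i$ is contained in $W$; and
\item[(B3)] for some $j$ with $b_0 < j < b_1$, at least three transient parts of $\cP_j$ meet $W$, and $|\cQ_j| \le k-1$.
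\end{itemize}

\begin{proposition}
\label{pro:reorder}
If the window is blocked on neither side, then there are times $a < b_1$ and $b \in [b_2,b_3)$ for which the following tree carries a solution. Instead of adding $S_{a+1},\dots,S_b$ to $X_a$, first add the nonempty sets $S_i \cap U$ in order, and then add the nonempty sets $S_i \cap W$ in order, each built by restriction. The rest of the tree is unchanged.
\end{proposition}

\begin{proof}
Suppose first that none of the times in $[b_0,b_3)$ at which $n_W$ is least is $W$-safe. Proposition~\ref{pro:hook} gives (B1) and shows that the least value is positive, which gives~(B2). Every $\cQ_i$ in this range has at least two transient parts meeting $W$: either $n_W(i) \ge 2$, or $i$ is not safe and so $\cQ_i$ also has a mixed transient part. Take a vertex of $W$ in a transient part of $\cQ_{b_0}$. It lies in a transient part of $\cP_{b_0+1}$ and in a pillar of $\cP_{b_1}$. Let $j$ be the last time at which its part is transient. This part joins a pillar in $\cQ_j$, so $j$ satisfies~(B3), and the window is blocked.

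We may therefore choose a $W$-safe time $a \in [b_0,b_1)$ and a $U$-safe time $b \in [b_2,b_3)$ such that $n_W(a) \le n_W(i)$ and $n_U(b) \le n_U(i)$ for all $i \in [b_0,b_3)$. We define partitions for all $a < i \le b$ in both phases, and afterward omit the steps that add nothing.

In the first phase, the sets are $(X_i \cap U) \cup (X_a \cap W)$. Restrict $\cP_i$ to this set, and split off as separate parts the transient parts of $\cQ_a$ contained in~$W$. Every other part meets the base or $U$, so there are at most $|\cP_i| - n_W(i) + n_W(a) \le k$ parts. These partitions are nested, starting from $\cP_a$, and they inherit (D2) from~$\cP_i$.

In the second phase, the sets are $(X_b \cap U) \cup (X_i \cap W)$, and the parts are
\begin{itemize}
\item the sets $R \cap W$, for the transient parts $R$ of $\cP_i^{a,W}$;
\item the transient parts of $\cQ_b$ contained in $U$; and
\item for each fate, the set of its remaining vertices.
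\end{itemize}
There are at most $|\cP_i| - n_U(i) + n_U(b) \le k$ of them. After this phase we use $\cP_i^{b,U}$ for $b < i \le e$, which satisfies (D2) by safety, and then the original partitions.

We next check~(D1). At the end of the first phase, the vertices of $X_a \cap W$ that were not split off lie in pillars, by Proposition~\ref{pro:fates}(d). They also lie in pillars of $\cP_{a+1}^{a,W}$. Each other part is a split-off part or lies in the intersection of $U$ with one part of $\cQ_b$. So the first phase nests into the second. The second phase is nested because the $\cP_i^{a,W}$ are. Its last partition nests into $\cP_{b+1}^{b,U}$ because $\cP_b^{a,W} = \cP_b$.

It remains to check (D2) in the second phase. Let $xy$ be an edge from an earlier vertex $x$ to $y \in S_i \cap W$, and let $R$ be the part of $\cP_i^{a,W}$ containing~$y$. If $x \in W$, let $R'$ be the part containing~$x$. If $x \in U$, let $R'$ be the pillar of the fate of $x$; then $y$ has a neighbor in the core of this fate by Proposition~\ref{pro:fates}(a,b). In both cases, safety shows that $R$ is complete to~$R'$. If both are transient, then they contain the new parts of $y$ and~$x$. If both are pillars, then their whole fates are complete to each other. Otherwise one is a transient part $T$ and the other is the pillar of a fate~$F$. By Proposition~\ref{pro:fates}(a,b), the set $T \cap W$ is complete to $F \cap U$ as well as to this pillar. The new parts are $T \cap W$ and a subset of the union of these two sets, so (D2) holds.
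\end{proof}

When a window is blocked, we try to build the two sides separately instead. A mixed fate $F$ is \emph{harmless} if it is complete to every fate $F'$, possibly $F$ itself, that is joined to $F$ by an edge with one end on each side.

\begin{proposition}
\label{pro:separate}
Suppose that $j$ is $U$-safe, that $X_j$ is mixed, and that $|\cQ_j| \le k-1$. Suppose also that the adjacency between a vertex of $X_j \cap U$ and a vertex of $X_j \cap W$ depends only on their respective fates, and that at most one mixed fate is not harmless. Then there is a solution in which the subtree at $t_j$ is replaced by a node joining its restrictions to $U$ and to $W$, and the rest of the tree is unchanged.
\end{proposition}

\begin{proof}
Use $\cP_i^{j,U}$ for $j < i \le e$. At the new node, take the restriction of $\cP_{j+1}^{j,U}$ to $X_j$. It has at most $k-1$ parts, and its only mixed parts are pillars. If some mixed fate is not harmless, split its pillar according to the sides. This gives at most $k$ parts, and (D1) holds. If an edge crossing at the new node has an end in a harmless mixed fate, then the fates of its ends are complete to each other. Otherwise each of its two parts lies in one side and one fate, so these parts are complete to each other by hypothesis.
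\end{proof}

\section{Flowers}
\label{sec:flowers}

A set \emph{cuts} a petal if it contains some but not all of it.

\begin{observation}
\label{obs:cut}
A set with at most $r$ classes cuts at most $rq$ petals of a flower with $q$ colors.
\end{observation}

To see this, choose in each cut petal an irregular pair $x_i,y_i$ with only $x_i$ in the set. If $x_1$ and $x_2$ had the same color and class, then $\adj(x_1,y_1) = \adj(x_2,y_1) = H(x_1,y_1)$, a contradiction.

We apply Section~\ref{sec:paths} with one side $A$ a union of petals and the other side its complement~$K$. There are then at most $q + 2^q$ profiles. Suppose that some petal $\Pi^*$ is disjoint from $X_z$, where $z$ is the top of the window. The vertices of a fate have the same neighbors in $\Pi^*$, and we call the set of colors of these neighbors the \emph{row} of the fate. The definition of a flower gives the following rule.
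\begin{itemize}
\item[(R)] If $x$ has fate $F$ and $x'$ lies in a petal not containing $x$, then $x$ and $x'$ are adjacent precisely when the color of $x'$ is in the row of~$F$. If $F$ contains a vertex of color $\gamma$, then its row is $\{\gamma' : H(\gamma,\gamma') = 1\}$.
\end{itemize}
Call a flower \emph{even} if, whenever one petal has two nonadjacent vertices with two given colors, every petal does.

\begin{proposition}
\label{pro:blocked}
In this setting, suppose that the flower is even and that the window is blocked on $W$, where $\{U,W\} = \{A,K\}$. With the notation of \textup{(B1)} and \textup{(B3)}, there are at most three fates, $B \subseteq W$, and $j$ is $U$-safe. If $W = A$, then the colors $\delta$ of $w$ and $\beta$ of $v$ satisfy $H(\delta,\beta) = 1$ and $H(\delta,\delta) = 0$, and the base contains no petal.
\end{proposition}

\begin{proof}
Since $\cP_j$ has at least three transient parts, there are at most three fates. Suppose that $B$ meets $U$, and choose $g \in U$ in its core. Both $D$ and $B$ then meet $A$, say in vertices of colors $\gamma$ and~$\gamma'$. By~(R) and the symmetry of $H$, every pair of vertices on opposite sides, one in $D$ and one in $B$, has adjacency $H(\gamma,\gamma')$. Since $u$ is adjacent to $v$, the vertex $y$ is adjacent to~$g$. Then $D$ is complete to $B$, although $v$ and $w$ are nonadjacent. Hence $B \subseteq W$.

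If $j$ were not $U$-safe, then $\cP_j$ would have a fourth transient part, so $D$ and $B$ would be the only fates. There would also be a $U$-hook, which requires two fates meeting~$U$. This is impossible.

Now let $W = A$. By~(R), the adjacencies of $u$ show that the row of $D$ contains $\beta$ and not~$\delta$. This gives the two entries of~$H$. Suppose that the base contains a petal. That petal has nonadjacent vertices $w'$ and $v'$ of colors $\delta$ and $\beta$; let $D'$ and $B'$ be their fates. By~(R), $y$ is adjacent to $v'$, so $D$ is complete to~$B'$. It follows that $B' \ne B$ and $D' \ne D$. The rows of $B$ and $B'$ contain $\delta$, while those of $D$ and $D'$ do not. Thus there are four fates, a contradiction.
\end{proof}

Theorem~\ref{thm:flower} is the following proposition for the trivial task.

\begin{proposition}
\label{pro:flower}
For every $q$ there are $N$ and $c$ with the following property. Suppose that an instance has a solution, and has a flower with $N$ petals and at most $q$ colors, in which the petals avoid $O$ and vertices of the same color have the same shade. Then some solution has a skeleton with at most $c$ members for which one of the petals is a union of pieces.
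\end{proposition}

\begin{proof}
We first define a measure of interleaving. The \emph{hull} of a petal $\Pi$ is the smallest subtree containing its leaves, and $r_\Pi$ is the root of the hull. Take $\Pi$ and its complement as the sides, and call a node $t$ mixed if $X_t$ is. A node with exactly one mixed child \emph{adds to} the side containing its other child. A mixed node at or below $r_\Pi$ is a \emph{turn} of $\Pi$ unless it and its mixed child both add to the same side. In particular, a mixed node with zero or two mixed children is a turn.

It suffices to find a solution in which some petal $\Pi$ has at most $c_0$ turns, where $c_0 \ge 2$ depends only on~$q$. Indeed, take a skeleton containing $r_\Pi$, the turns, and their children. A piece that meets $\Pi$ belongs to a member $x$ at or below $r_\Pi$. If $x$ is not mixed, the piece lies in~$\Pi$. If $x$ is mixed, then it is not a turn but has a turn below it, so its piece is $X_x \setminus X_y$, and all turns below $x$ lie at or below~$y$. The nodes from $x$ down to the parent of $y$ then add to the same side, so again the piece lies in~$\Pi$. We may thus take $c = 6(3c_0+3)$.

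\emph{Preparation.} Merge any two colors that have the same shade, the same row of $H$, and the same neighbors outside the petals. For each two remaining colors that are distinguished by a vertex outside the petals, choose one such vertex. We call these vertices and the vertices of $O$ \emph{special}; there are at most $q^2+k$ of them.

Discarding petals leaves a flower, and by retaining a fixed fraction of them we may assume that it is even. Fix a solution. If an internal node $t$ lies in the hull of $\Pi$, then $\Pi$ is cut by $X_t$ or by the sets of both children of~$t$. So by Observation~\ref{obs:cut}, a node lies in at most $2kq$ hulls. Repeatedly select a hull with a deepest root and discard the other hulls containing that root. This retains a fixed fraction of the petals, with pairwise disjoint hulls. From now on, only these count as petals. Their number is as large as we like if $N$ is large.

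Among the solutions in which the hulls are pairwise disjoint, choose one with the fewest turns in total. We may assume that every petal has more than $c_0$ turns. Note that if $t$ is in the hull of one petal, then $X_t$ cuts no other petal. Consequently, for all but at most one petal $\Pi$, some petal is disjoint from $X_{r_\Pi}$.

\emph{Inside one hull.} A \emph{triad} for $\Pi$ at a node $z$ consists of sets $F_1,F_2,F_3$, each contained in a part of $\cP_z$, and vertices $f_i \in F_i \cap \Pi$ of three different colors, such that
\begin{itemize}
\item the colors of $f_1$ and $f_2$ have different rows in $H$; and
\item for each $i$ there is an $i'$ such that $H(f_i,f_{i'}) = 1$ but $F_i$ is not complete to $F_{i'}$.
\end{itemize}
We claim that if some petal is disjoint from $X_{r_\Pi}$, then there is a node $z$ such that $X_z$ meets $\Pi$ and no other petal, and either $X_z$ contains a special vertex or there is a triad for $\Pi$ at~$z$.

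Let $K$ be the complement of~$\Pi$. The lowest common ancestor of two turns is a turn, so some path of mixed nodes in the hull has at least $\log_2 c_0$ turns. Keeping at least half of these turns, pass to a subpath on which either every $X_i$ contains another petal or no $X_i$ meets one. Choose checkpoints so that for consecutive checkpoints $a < b$, at least eight of $t_{a+1},\dots,t_b$ are turns. If $c_0$ is large enough, we obtain a window for the sides $\Pi$ and~$K$. Let $z$ be its top.

Neither Proposition~\ref{pro:reorder} nor, at a time $j > b_0$, Proposition~\ref{pro:separate} can apply. Each would replace a portion of the tree having at least eight turns of $\Pi$ by one having at most two, and outside that portion only the node immediately above it could become a turn. Any other petal meeting this portion has its hull in a subtree disjoint from $\Pi$, and such subtrees are kept intact. So the hulls would stay disjoint and the other petals would keep their numbers of turns, contrary to minimality. The window is therefore blocked on some side $W$, and we use the notation of Proposition~\ref{pro:blocked}.

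Suppose that $W = K$. Since $X_j$ cuts $\Pi$, there is an irregular pair $x,x'$ with only $x$ in~$X_j$. If the part of $\cP_j$ containing $x$ had a vertex $g \in K$, then (R) would give $\adj(x,x') = \adj(g,x') = H(x,x')$. So this part lies in~$\Pi$. Three transient parts meet $K$, so at most two pillars do. By Proposition~\ref{pro:fates}(b), $D$ and $B$ are the only fates meeting $K$, and $D$ is the only mixed fate. By~(R), each vertex of $X_j \cap K$ has the same neighbors in $\Pi$ as $w$ or as $v$, according to its fate. Proposition~\ref{pro:fates}(a) now shows that adjacency between the sides of $X_j$ depends only on fates. Thus Proposition~\ref{pro:separate} applies, which we have ruled out.

Hence $W = \Pi$. The base contains no petal, so $X_z$ meets no petal other than~$\Pi$. We may assume that $X_z$ has no special vertex. Two vertices of $\Pi$ in the same fate then have the same color, since they agree in shade, on the special vertices, and on a petal outside~$X_z$. Together with~(R), this shows that adjacency between the sides of $X_j$ depends only on fates. As Proposition~\ref{pro:separate} does not apply, there is a third fate $P$ that is mixed and not harmless. Let $\pi$ be the color of $P \cap \Pi$.

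We show that $\pi \notin \{\delta,\beta\}$. There are three pillars, so $\cP_j$ has exactly three transient parts, all meeting~$\Pi$. Every vertex of $X_j \cap K$ therefore lies in a pillar or a mixed transient part of $\cQ_j$. By Proposition~\ref{pro:hook}, it has the same neighbors outside $X_j$ as the core of its fate, which is $D$ or~$P$. Its neighbors in $\Pi$ are given by~(R). So its shade and its neighbors outside $X_j \cap K$ are determined by the color $\delta$ or $\pi$ of its fate. If $\pi = \delta$, then $X_j \cap K$ has one class and one shade. If $\pi = \beta$, then $y$ is adjacent to a vertex of $K$ in the core of $P$, so $D$ is complete to~$P$. In that case, each of $X_j \cap K \cap D$ and $X_j \cap K \cap P$ has one class and one shade.

In both cases, Observation~\ref{obs:module} rebuilds the subtree on $X_j$ so that $X_j \cap K$ occupies at most two whole subtrees. At most three mixed nodes of the new subtree have two mixed children or a child within $K$, and each of its turns is one of these nodes or the parent of one. So it has at most six turns. One more may appear immediately above it, but the old subtree had at least eight, and the other hulls are unaffected. This contradicts minimality.

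The colors $\delta$, $\beta$, and $\pi$ are thus distinct. We have $H(\delta,\beta) = 1 \ne H(\delta,\delta)$, and $D$ is not complete to~$B$. Since $P$ is not harmless, (R) gives a fate of some color $\gamma$ with $H(\pi,\gamma) = 1$ to which $P$ is not complete. So $D,B,P$ form a triad, proving the claim.

\emph{Across many hulls.} Let $z_\Pi$ be the node given by the claim. These nodes are pairwise incomparable. Walk from the root to a leaf, always choosing a child whose subtree contains the most nodes $z_\Pi$, and number this path upward. The number of times $s$ for which $S_s$ contains some $X_{z_\Pi}$ tends to infinity with~$N$. Keep one such petal for each such time. Discard the petal meeting $X_0$, if any, and those whose $S_s$ contains a special vertex. Each remaining petal has a triad inside its set~$S_s$.

The \emph{span} of a petal is the shortest interval of times whose sets $S_i$ cover it. If a span has more than one time, then the corresponding nodes lie in the hull, so spans of this kind are pairwise disjoint. The spans with one time are pairwise disjoint by our choice. We keep the more numerous kind. Let $\Pi^*$ be the last of these petals, let $A$ be the union of the others, and now let $K$ be the complement of~$A$. Take as checkpoints the last times of the spans of the petals in~$A$. If $N$ is large enough, we obtain a window for the sides $A$ and $K$. The petal $\Pi^*$ avoids its top, and its base contains a petal.

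If this window is not blocked, apply Proposition~\ref{pro:reorder}. A petal of $A$ whose span lies in $(b_1,b_2]$ is then added by consecutive steps that add nothing else. It has at most two turns, and we are done.

Otherwise, Proposition~\ref{pro:blocked} shows that the window is blocked on $K$ and that some fate lies within~$K$. Choose a petal $\Pi \subseteq A$ whose span lies in $(b_0,b_1]$, and let its triad lie in~$S_s$. The vertices $f_1$ and $f_2$ have different fates by~(R), so there are at least three pillars. Each $F_i$ lies in one part of $\cP_s$. These three parts are distinct by Observation~\ref{obs:uniform}, because any two of the $f_i$ differ in shade, on a special vertex, or on~$\Pi^*$.

None of these three parts is a pillar. If the one containing $F_i$ were, then the core of its fate would contain a vertex $x \in A$, and $x \notin \Pi$. By~(R), $x$ would be adjacent to $f_{i'}$. This edge would cross at $t_s$, making $F_i$ complete to $F_{i'}$. Hence $\cP_s$ has three pillars, three transient parts meeting $A$, and, by~(B2), a transient part within~$K$. These are seven parts, which is impossible.
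\end{proof}

\section{Bundles}
\label{sec:bundles}

We now fix the input graph $G$, with vertex set $V$, and set
\[
	\rho = k2^k \qquad\text{and}\qquad q = 2^{\rho + 2^\rho}.
\]
From here on, classes are taken in~$G$. A \emph{petal of $G$} is a nonempty set with at most $q$ classes, together with a symmetric $0/1$ matrix $H$ on these classes, such that the set is connected by its irregular pairs. Two petals are \emph{parallel} if they are equal, or if they are disjoint and some bijection between their classes preserves $H$ and makes them a flower, with the classes as colors.

\begin{proposition}
\label{pro:parallel}
Being parallel is an equivalence relation, and each equivalence class is a flower.
\end{proposition}

\begin{proof}
Let $\Sigma$ and $\Sigma'$ be parallel to $\Pi$ and different from it. Color both by the classes of $\Pi$, and let $p_i \in \Pi$ have color~$i$. If $\Sigma$ and $\Sigma'$ are disjoint, then for $x \in \Sigma$ of color $i$ and $y \in \Sigma'$ we have $\adj(x,y) = \adj(p_i,y) = H(x,y)$. Vertices of the same color in $\Sigma$ and $\Sigma'$ agree on $\Pi$ and outside the three petals, so $\Sigma$ and $\Sigma'$ are parallel.

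Suppose instead that some $x$ has color $i$ in $\Sigma$ and color $i'$ in~$\Sigma'$. Its neighbors in $\Pi$ show that rows $i$ and $i'$ of $H$ are equal, so $p_i$ and $p_{i'}$ agree on $\Sigma \cup \Sigma'$. Elsewhere outside $\Pi$, both agree with~$x$. Thus $i = i'$. For $y \in \Sigma \setminus \Sigma'$ we have $\adj(x,y) = \adj(p_i,y) = H(x,y)$. No irregular pair of $\Sigma$ leaves $\Sigma \cap \Sigma'$, so $\Sigma \subseteq \Sigma'$. By symmetry, the two petals are equal, and so are their colorings.
\end{proof}

We call these equivalence classes \emph{bundles}. The proof also shows that the correspondence between the classes of parallel petals is unique. Different bundles can overlap, but only in a limited way.

\begin{proposition}
\label{pro:overlap}
Let $\cC$ and $\cD$ be different bundles, and suppose that $\Pi \in \cC$ meets $\Sigma \in \cD$. If $\Pi$ is disjoint from more than $q^2$ petals of $\cD$, then $\Sigma$ meets all but at most one petal of~$\cC$.
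\end{proposition}

\begin{proof}
Suppose that two petals of $\cC$ avoid~$\Sigma$. By Observation~\ref{obs:cut}, some $\Sigma' \in \cD$ avoids $\Pi$ and is not cut by the first of the two. It is then disjoint from one of the two, say~$\Pi'$. For $x \in \Pi \cap \Sigma$ and $y \in \Pi$, let $x' \in \Sigma'$ have the color of $x$ in $\cD$, and let $y' \in \Pi'$ have the color of $y$ in~$\cC$. Then
\[
	\adj(x',y) = \adj(x',y') = \adj(x,y') = H_{\cC}(x,y).
\]
If $y \notin \Sigma$, the left side equals $\adj(x,y)$. By connectivity, $\Pi \subseteq \Sigma$, and the symmetric calculation gives $\Sigma \subseteq \Pi$. The left side therefore equals $H_{\cD}(x,y)$, so $\Pi$ and $\Sigma$ are the same petal, a contradiction.
\end{proof}

A bundle is \emph{shared} by a partition of $V$ if two parts each contain more than $q^2$ of its petals. Proposition~\ref{pro:overlap} has the following consequence.

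\begin{observation}
\label{obs:shared}
Let $\cC$ and $\cD$ be different shared bundles, and let $\Pi \in \cC$ lie within a part. Any petal of $\cD$ meeting $\Pi$ meets all but at most one petal of $\cC$, and so lies within no part.
\end{observation}

\begin{proposition}
\label{pro:few-shared}
If $Z$ has at most $q$ classes, then at most $2^{q2^q}$ bundles are shared by $\{Z, V \setminus Z\}$. If $Z$ is a petal whose bundle has at least three members, then none is.
\end{proposition}

\begin{proof}
The set $V \setminus Z$ has at most $2^q$ classes. For a shared bundle $\cC$, choose a petal $\Pi \subseteq Z$ and a petal disjoint from~$Z$. For $x \in \Pi$, let $\bar x$ be a vertex of the same color in the second petal. Assign to $x$ the pair consisting of its class in $Z$ and the class of $\bar x$ in $V \setminus Z$. This pair depends only on the color of~$x$. Conversely, it determines the neighbors of $x$ in $V \setminus Z$ and in $Z \setminus \Pi$, and hence the color.

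Suppose that another shared bundle $\cD$, with petal $\Sigma \subseteq Z$, gives the same set of pairs. By Observation~\ref{obs:shared}, $\Pi$ and $\Sigma$ are disjoint. Vertices with the same pair agree outside $\Pi \cup \Sigma$. If $x,x' \in \Pi$ and $y \in \Sigma$ has the pair of $x'$, then
\[
	\adj(x,y) = \adj(x,\bar y) = \adj(x,\overline{x'}) = H_{\cC}(x,x').
\]
By symmetry this is also the corresponding entry of $H_{\cD}$. Thus $\Pi$ and $\Sigma$ are parallel, a contradiction. The first claim follows.

If $Z$ is a petal, then a shared bundle is not the bundle of $Z$, and it has a petal $\Sigma \subseteq Z$. This $\Sigma$ meets only one petal in the bundle of $Z$, so Proposition~\ref{pro:overlap} gives the second claim.
\end{proof}

We next show that bundles account for all of the exponential freedom in choosing a set with few classes. The method of describing such sets as the closed sets of a digraph determined by a few vertices was used by Boja\'nczyk, Pilipczuk, Przybyszewski, Soko{\l}owski, and Stamoulis~\cite{lowrank} for sets of bounded cut-rank.

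\begin{proposition}
\label{pro:patterns}
In polynomial time one can list tuples $(X_0;\cA_1,\dots,\cA_{2^q})$, where $X_0 \subseteq V$ and each $\cA_i$ is a subset of a bundle, with the following property. Every set with at most $\rho$ classes is, for one of these tuples, the union of $X_0$ and some members of the~$\cA_i$.
\end{proposition}

\begin{proof}
We list $\varnothing$ and $V$ separately. For any other set $X$ with at most $\rho$ classes, we construct a suitable tuple in polynomial time from a bounded number of vertices. The algorithm tries all choices of these vertices, keeping the tuples in which each $\cA_i$ consists of pairwise parallel petals.

Let $R$ and $R'$ contain one vertex from each class of $X$ and of $V \setminus X$, respectively. Color every vertex by its neighborhood in $R \cup R'$, which uses at most $q$ colors. For $x \notin R'$, let $\alpha(x)$ be the vertex of $R$ with the same neighbors in $R'$, if there is one. For $y \notin R$, let $\alpha'(y)$ be the vertex of $R'$ with the same neighbors in $R$, if there is one. When both exist, set $M(x,y) = \adj(\alpha(x),\alpha'(y))$, which depends only on the colors. Draw an arc $x \to y$ if, in addition, $x \ne y$ and $\adj(x,y) \ne M(x,y)$.

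If $x \in X$ and $y \notin X$, then $\alpha(x)$ and $\alpha'(y)$ represent their classes, so no arc leaves~$X$. The vertices reachable from a vertex with $\alpha'$ undefined lie in $X$; call them \emph{inner}. The vertices that reach a vertex with $\alpha$ undefined lie outside $X$; call them \emph{outer}. Call the rest \emph{open}. No arc goes from an inner vertex to an open one, or from an open vertex to an outer one. So the color of an open vertex determines its inner and outer neighbors.

Let $\Pi$ and $\Sigma$ be strong components of open vertices that have the same set of colors and are incomparable under reachability. We claim that they are parallel petals. For $x \in \Pi$ and $y \in \Sigma$ we have $\adj(x,y) = M(x,y) = M(y,x)$. Thus $M$ is symmetric on these colors, and the arcs inside each component are its irregular pairs. Suppose that $x \in \Pi$ and $y \in \Sigma$ have the same color but differ on an open vertex $g \notin \Pi \cup \Sigma$. Then one of $x,y$ has an arc to $g$, and one of $x,y$ has an arc from~$g$. This puts $g$ in $\Pi \cup \Sigma$ or makes the components comparable, a contradiction. So $\Pi$ and $\Sigma$ form a flower. Merging the colors that have the same row and the same neighbors outside $\Pi \cup \Sigma$ turns the colors into the classes of both sets, which proves the claim.

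For each set of colors, consider the open components in $X$ with exactly these colors. If there are any, choose one, $\Pi$, that is not reachable from the others. Let the corresponding $\cA_i$ consist of all open components with these colors that are incomparable with~$\Pi$. If there are none, let $\cA_i$ be empty. Let $X_0$ consist of the inner vertices and all vertices reachable from the chosen components. Then $X_0 \subseteq X$, and every open component in $X$ lies in $X_0$ or belongs to some~$\cA_i$.
\end{proof}

\section{Sorting petals}
\label{sec:sorting}

A \emph{mark} for a task $\tau = (O,\Lambda)$ is a pair consisting of a shade and a set of vertices of~$O$. There are at most $\rho$ marks. A marking $\mu$ of a set $Z \subseteq V$ defines an instance on the disjoint union of $G[Z]$ and $O$, in which the mark of each vertex of $Z$ gives its shade and its neighbors in~$O$. We say that $(Z,\mu)$ \emph{solves} $\tau$ if this instance has a solution. The marking is \emph{exact} if two vertices have the same mark precisely when they lie in the same class of~$Z$. A set with an exact marking has at most $\rho$ classes, and every set has only boundedly many exact markings.

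A \emph{scheme} with $m$ pieces consists of tasks $\tau_1,\dots,\tau_m$, a set of \emph{kinds}, a graph on the kinds, and a \emph{name} for each kind. Here a kind is a pair consisting of an index $i$ and a mark for $\tau_i$, and a name is a mark or an element of~$[q]$. For each $m$ there are finitely many schemes. Suppose that the vertices of a set $Z$ have been given names. A \emph{realization} of the scheme on $Z$ is a partition of $Z$ into nonempty pieces $Z_1,\dots,Z_m$ with exact markings $\mu_i$ such that
\begin{itemize}
\item $(Z_i,\mu_i)$ solves $\tau_i$;
\item for $x \in Z_i$, the pair $(i,\mu_i(x))$ is a kind with the same name as $x$; and
\item vertices in different pieces are adjacent precisely when their kinds are.
\end{itemize}

Solutions for the pieces can be \emph{assembled} by grafting some into the holes of others, joining partial results and the leaf $O$ at new nodes, and applying maps $[k] \to [k]$ to the labels. For a fixed number of pieces, there are only boundedly many ways to attempt this, and the result of each attempt can be checked in polynomial time.

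\begin{proposition}
\label{pro:assemble}
Let $\mu$ be exact, and fix a solution of $\tau$ for $(Z,\mu)$ and a skeleton of it. With the marks as names, the pieces of the skeleton realize a scheme $\sigma$ with the following property. Given any realization of $\sigma$ on a marked set $(Z',\mu')$ and any solutions for its pieces, a solution of $\tau$ for $(Z',\mu')$ can be assembled from them.
\end{proposition}

\begin{proof}
For a member $x$ of the skeleton, call two vertices of $X_x$ \emph{$x$-equivalent} if they have the same shade and the same neighbors outside $X_x$ in the instance. The vertices of a part of $\cP_x$ are $x$-equivalent, so there are at most $k$ equivalence classes, which we number. Let $\Lambda_x$ be the graph on $\cP_x$ in which two parts are adjacent if they are complete to each other.

A piece $X_x \setminus X_y$ receives the task $(\Lambda_y,\Lambda_x)$, and a piece $X_x$ receives the task $(\varnothing,\Lambda_x)$. In both cases the shades are the $x$-equivalence classes. Mark each vertex of the piece by its $x$-equivalence class and by the parts of $\cP_y$, if any, to which it is adjacent. The subtree at $x$, with each part of $\cP_y$ contracted to a vertex, solves this task. Two vertices of the piece receive the same mark precisely when they have the same mark under $\mu$ and the same neighbors in the rest of~$Z$. Since $\mu$ is exact, so is the new marking. The kinds that occur therefore determine the names and the adjacencies between pieces, and this defines~$\sigma$.

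Now take a realization on $(Z',\mu')$. For $g \in Z'$, let $\hat g \in Z$ be a vertex of the same kind, and let $\hat g = g$ for $g$ in the hole. This map preserves shades, as well as adjacencies between different pieces and between the pieces and the hole. Let $X'_x = \{g : \hat g \in X_x\}$. Working up the skeleton, we build a derivation of $X'_x$ and a map $\lambda_x\colon X'_x \to \cP_x$, constant on the parts at its root, such that
\begin{itemize}
\item $\hat g$ is $x$-equivalent to the vertices of $\lambda_x(g)$; and
\item parts adjacent in $\Lambda_x$ have preimages that are complete to each other.
\end{itemize}
For a member of form~(i), we use the given solution, or the identity map on the hole.

For form~(ii), the first property for $y$ shows that a vertex of the new piece is adjacent to $g \in X'_y$ precisely when its mark lists $\lambda_y(g)$. By the second property, we may graft the derivation of $X'_y$ into the hole of the given solution. Since $y$-equivalent vertices are $x$-equivalent, both properties hold for~$x$.

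For form~(iii), join the derivations for the two children. Obtain $\lambda_x$ by following their maps with the inclusions into parts of $\cP_x$, and use its preimages as the parts. By the first property for the children, vertices under different children are adjacent precisely when the original parts assigned to them by the children's maps are complete to each other. Condition (D2) and both properties for $x$ are therefore inherited from the original solution.

At the root, we compose $\lambda_x$ with the original map to~$\Lambda$.
\end{proof}

Let $N$ and $c$ be given by Proposition~\ref{pro:flower} for our value of~$q$. Number the colors of each bundle by elements of $[q]$, and use these as names. The \emph{type} of a petal is the set of schemes with at most $c$ pieces that have a realization on it. A \emph{species} consists of the petals of one bundle that have a given type. Each bundle splits into boundedly many species, in a way that does not depend on the numbering.

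\begin{proposition}
\label{pro:replace}
Suppose that $\mu$ is exact and $(Z,\mu)$ solves~$\tau$. Among any $N$ petals of one species contained in $Z$, there is a petal $\Pi$ with the following property. For every petal $\Pi'$ of this species disjoint from $Z$, the set $(Z \setminus \Pi) \cup \Pi'$ solves $\tau$ when each color of $\Pi'$ receives the mark of that color in~$\Pi$.
\end{proposition}

\begin{proof}
In these $N$ petals, vertices of the same color lie in the same class of $Z$, and so have the same mark. Proposition~\ref{pro:flower} therefore applies to the instance. It gives a solution and a skeleton in which some $\Pi$ is a union of at most $c$ pieces. Let $\sigma$ be the scheme from Proposition~\ref{pro:assemble}. By exactness, the kind of a vertex of $\Pi$ determines its color. Thus the pieces within $\Pi$, with colors as names, realize a scheme in the type of~$\Pi$. This scheme also has a realization on~$\Pi'$. Vertices of the same color in $\Pi$ and $\Pi'$ have the same neighbors in $Z \setminus \Pi$, so the pieces of $\Pi'$ and the old pieces outside $\Pi$ together realize~$\sigma$.
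\end{proof}

Fix a linear order on $V$, and order the petals of each species $\cS$ by their least vertices. The petals contained in a set $Z$ fall into maximal intervals of this order, which we call \emph{runs}. We write $\runs_{\cS}(Z)$ for their number. Set
\[
	E_m = 2m(N+q^2) + 3m + 1.
\]

\begin{proposition}
\label{pro:sort}
Suppose that the names on $Z$ are constant on its classes, and that $Z_1,\dots,Z_m$ realize a scheme on~$Z$. Then the scheme has a realization $Z'_1,\dots,Z'_m$ on $Z$ such that, for every species $\cS$ and every $i$,
\[
	\runs_{\cS}(Z'_i) \le \theta_{\cS,i} \runs_{\cS}(Z) + E_m.
\]
Here $\theta_{\cS,i}$ is the fraction of the petals of $\cS$ contained in $Z$ that are contained in $Z_i$, taken to be $0$ if $Z$ contains none.
\end{proposition}

\begin{proof}
Suppose that we are given $N$ petals of a species in $Z_i$ and $N$ petals of the same species in another piece~$Z_j$. By Proposition~\ref{pro:replace}, we can choose one of each, $\Pi$ and $\Pi'$, and \emph{swap} them so that both pieces still solve their tasks. The result is again a realization. Indeed, for two vertices not both in $\Pi$ or both in $\Pi'$, adjacency is unchanged when vertices of either petal are replaced by vertices of the same color in the other. So exactness and the adjacencies between kinds are preserved. The names are preserved because vertices of the same color in $\Pi$ and $\Pi'$ lie in one class of~$Z$.

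We swap only within bundles shared by the partition $\{V \setminus Z, Z_1,\dots,Z_m\}$. A swap in a bundle $\cC$ does not change how many petals of each of its species lie in each part. If $\cD \ne \cC$ is shared before the swap, then Observation~\ref{obs:shared} shows that any petal of $\cD$ meeting $\Pi \cup \Pi'$ meets all but at most one petal of~$\cC$. It lies within no part, either before or after the swap. Thus each part contains the same petals of $\cD$ as before. Reversing the swap gives the same conclusion if $\cD$ is shared afterward. The set of shared bundles therefore never changes, and we can treat their species independently.

By Observation~\ref{obs:cut}, at most $mq^2$ petals of a bundle lie within no part. If the bundle is not shared, all but $2mq^2$ of its petals lie in a single part. Each of its species then has at most $2mq^2+1 \le E_m$ runs in each piece.

Now let $\cS$ be a species of a shared bundle. Suppose that $Z$ contains $n > 0$ of its petals, in $r$ runs, and that $Z_i$ contains $n_i$ of them. Arrange the $n$ petals in a cycle, in order, and call the first petal of each run a \emph{leader}. The cyclic intervals of length $n_1$ contain $rn_1/n$ leaders on average, and shifting an interval by one place changes its count by at most one. So some interval $\cT_1$ has a count within one of the average. Remove it, close up the cycle, and choose $\cT_2,\dots,\cT_m$ in the same way, with $|\cT_i| = n_i$. Each choice adds at most one to the error, so $\cT_i$ contains at most $rn_i/n + m$ leaders. It is also a union of at most $2m+1$ intervals in the ordered list of the $n$ petals. Hence $\cT_i$ forms at most $rn_i/n + 3m+1$ intervals of~$\cS$.

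Call a petal \emph{placed} if it belongs to $\cT_i$ and lies in $Z_i$ for the same~$i$. As long as some $Z_i$ contains $N$ petals of $\cS \setminus \cT_i$ while another piece contains $N$ petals of $\cT_i$, swap one of each. This increases the number of placed petals, so the process ends. At the end, for each $i$, either $Z_i$ contains fewer than $N$ petals of $\cS \setminus \cT_i$, or fewer than $m(N+q^2)$ petals of $\cT_i$ fail to lie in~$Z_i$. Since $Z_i$ contains exactly $|\cT_i|$ petals of $\cS$, these petals differ from $\cT_i$ in at most $2m(N+q^2)$ members. Each such member changes the number of runs by at most one, which gives the bound.
\end{proof}

\section{The algorithm}
\label{sec:algorithm}

By Proposition~\ref{pro:few-shared}, there is a constant $L$ such that, for every set $Z$ with at most $q$ classes, the bundles shared by $\{Z, V \setminus Z\}$ have at most $L$ species in all. For every other species, Observation~\ref{obs:cut} gives
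\begin{equation}
\label{eq:unshared}
	\runs_{\cS}(Z) \le 2q^2+1.
\end{equation}
Set $m = \max\{c,\, 6(3L+3)\}$ and $C = 2E_m + 4q^2 + 2$. These constants do not depend on~$G$. We call a nonempty set $Z$ \emph{tidy} if it has at most $\rho$ classes and $\runs_{\cS}(Z) \le C$ for every species~$\cS$. The next proposition shows that tidy sets suffice both for solving tasks and for computing types.

\begin{proposition}
\label{pro:tidy}
\textup{(a)} Suppose that $Z$ is tidy, $|Z| \ge 2$, $\mu$ is exact, and $(Z,\mu)$ solves~$\tau$. Then there is a realization on $Z$ with between $2$ and $m$ pieces, all tidy, such that a solution of $\tau$ can be assembled from any solutions for the pieces.

\textup{(b)} If a petal lies in a bundle with at least three members, then every scheme in its type has a realization on it with tidy pieces.
\end{proposition}

\begin{proof}
For~(a), fix a solution. For each species of a shared bundle with at least two petals in $Z$, select the lowest node whose set contains more than half of these petals, together with its two children. Also select the leaf of one vertex of~$Z$. The selected nodes lie in a skeleton with between $2$ and $m$ pieces. For each of these species, every piece lies under one of the two children or avoids the selected node, so it contains at most half of the petals.

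Apply Proposition~\ref{pro:assemble} and then Proposition~\ref{pro:sort}. For the species just considered, each new piece has at most $C/2 + E_m \le C$ runs. All other species satisfy~\eqref{eq:unshared}, so each new piece has at most $2q^2+1+E_m \le C$ runs. The pieces have exact markings, and are therefore tidy.

For~(b), Proposition~\ref{pro:few-shared} shows that the petal satisfies~\eqref{eq:unshared} for every species. Proposition~\ref{pro:sort} then gives tidy pieces.
\end{proof}

To list the tidy sets we need the types of petals, and to compute types we need to solve tasks. We do both in order of size.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First compute the tuples of Proposition~\ref{pro:patterns}. Call a family $\cA_i$ in one of these tuples \emph{large} if it has at least three members. For $s = 1,\dots,|V|$, we compute
\begin{itemize}
\item[(1)] a list of $s$-vertex sets that includes every tidy set of this size;
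\item[(2)] stored solutions for some triples $(Z,\mu,\tau)$ with $Z$ listed and $\mu$ exact, at most one per triple, including one whenever $Z$ is tidy and $(Z,\mu)$ solves $\tau$; and
\item[(3)] the types of the $s$-vertex petals in each large family, under a common numbering of the colors of that family.
\end{itemize}

For~(1), begin by listing the $s$-vertex petals in all the families. Any other tidy set $Z$ of size $s$ is, for some tuple, the union of $X_0$ and all members of the $\cA_i$ that it contains, and these members have fewer than $s$ vertices. In a family that is not large, we try every subset. In a large family, the earlier stages have divided the members with fewer than $s$ vertices into boundedly many species. Within each of these ordered lists, the members contained in $Z$ form at most $C$ intervals, and we try all choices of these intervals. We list each resulting union that has $s$ vertices. The number of choices is bounded by a fixed polynomial in $|V|$, independently of~$s$.

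For~(2) with $s = 1$, the instance has at most $k+1$ vertices, and we use exhaustive search. For $s \ge 2$, we try every partition of $Z$ into between $2$ and $m$ previously listed sets, every choice of their stored solutions, and every way of assembling these. We store a result only after checking that it is a solution. There are polynomially many trials. By Proposition~\ref{pro:tidy}(a) and induction, one of them succeeds whenever $Z$ is tidy and a solution exists.

For~(3), we try every partition of the petal into at most $c$ listed sets and every choice of stored triples for them, and we record the schemes that they realize. Every recorded scheme belongs to the type, and by Proposition~\ref{pro:tidy}(b), every scheme in the type is recorded.

Each stage takes polynomial time. The set $V$ is tidy, because it has one class and at most one run in each species. So at the end, a solution of the trivial task is stored for $V$ precisely when $G$ has a derivation. By Observation~\ref{obs:expression}, this decides whether $\cw(G) \le k$ and gives a $k$-expression when there is one.
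\end{proof}

\subsection*{Tool use disclosure}

The arguments and text of this paper were produced by Claude, an AI model. The proofs have not been checked by a proof assistant, and the algorithm has not been implemented.

\end{document}
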